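# An injective Banach space that is not isomorphic to any 1-injective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a 2-injective Banach space that is not isomorphic to $C(T)$ for any extremally disconnected compact space $T$. This gives a negative answer to the classical problem of whether every injective Banach space is isomorphic to a 1-injective one. It also gives a compact projective condensed abelian group that is not free on any extremally disconnected set, which answers a question of Clausen and Scholze.

## 1. Introduction

A Banach space $X$ is *$\lambda$-injective* if every operator $t$ from a subspace of a Banach space into $X$ extends to the whole space with norm at most $\lambda\|t\|$. It is *injective* if it is $\lambda$-injective for some $\lambda$. Up to isomorphism, the injective spaces are the complemented subspaces of the spaces $\ell_\infty(I)=C(\beta I)$.

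Call a compact Hausdorff space *Stonean* if it is extremally disconnected. By the theorem of Goodner, Nachbin and Kelley [Go, Na, Ke], and of Hasumi [Has] for complex scalars, the 1-injective spaces are, up to isometry, the spaces $C(T)$ with $T$ Stonean. The isomorphic version of this theorem is a long-standing open problem; see, for instance, the introduction of [ACCGM].

**Problem 1.** Is every injective Banach space isomorphic to a 1-injective space?

Clausen and Scholze ask the analogous question with integer coefficients [CS, Question 3.6].

**Problem 2.** Is every compact projective condensed abelian group isomorphic to $\mathbb Z[T]$ for some Stonean $T$?

### Previous results

Problem 1 has a positive answer in the following cases:

- injective subspaces of $\ell_\infty$ (Lindenstrauss [Li]);
- injective biduals (Haydon [Hay]);
- spaces $C(K)$ that are $\lambda$-injective for some $\lambda<2$ (Amir [Am], Isbell and Semadeni [IS]);
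- spaces that are $(1+\varepsilon)$-injective for every $\varepsilon>0$ (Lindenstrauss for real scalars, and recently Kania and Lewicki for complex scalars; see [KL]).

Wolfe [Wo] described the compact spaces $K$ with the countable chain condition (ccc) for which $C(K)$ is $\lambda$-injective with $\lambda<3$. Rosenthal showed that every infinite-dimensional injective space contains $\ell_\infty$ [Ro1], and that a 1-injective space need not be isomorphic to a dual space [Ro2]. Plebanek and Salguero-Alarcón [PS] found a complemented subspace of a $C(K)$-space that is not isomorphic to any $C(K)$-space. Their space does not contain $\ell_\infty$, so it is not injective.

### New results

We answer both problems negatively. Scalars are real unless stated otherwise, $\mathfrak c=2^{\aleph_0}$, and $Y\hookrightarrow Z$ means that $Y$ is isomorphic to a subspace of $Z$.

**Theorem A.** There are a ccc Stonean space $S$ of weight $\mathfrak c^+$ and a nowhere dense retract $F\subseteq S$ such that
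$$X=\{f\in C(S): f|_F=0\}$$
is 2-injective and is not isomorphic to any 1-injective space. More strongly, there is no 1-injective space $Y$ with $X\hookrightarrow Y\hookrightarrow X^m$ for some finite $m$.

**Corollary B.**

1. Problem 1 also has a negative answer for complex scalars.
2. The space $C(S/F)$ is 3-injective and is not isomorphic to any 1-injective space.
3. Problem 2 has a negative answer.

**Theorem C.** Neither $X$ nor the 1-injective space $C(S)$ is isomorphic to its square.

We do not decide whether every injective space is isomorphic to $C(K)$ for some arbitrary compact $K$.

### Method

The strategy has parallels in Marquès and Reggio [MR], who characterise compact ordered spaces through the projective objects $\beta I$. They enrich the category in posets, so that equations between maps relax to inequalities. They also control a subobject through the filter of complemented subobjects containing it.

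We apply analogous devices to linear retracts of $C(\beta I)$, although we need no theorem from [MR]. We order operators by positivity and replace retracts, $QJ=\mathrm{id}$, by *lax retracts*, $QJ\ge \mathrm{id}$. We then attach a separate invariant to each member of the filter of clopen neighbourhoods of $F$. These invariants prevent $C(F)$ from being a lax retract of $X$. On the other hand, lax retractions can be glued over a Stonean space, and this would make $C(F)$ a lax retract of any 1-injective space isomorphic to $X$.

The invariants come from Shelah's method for building rigid complete Boolean algebras: use $\omega$-sequences converging to points of disjoint stationary sets, and attach a new algebra below each element in turn [Sh1, Sh2]. We need a version that obstructs positive operators as well as homomorphisms. For this we add a counting argument of the kind used for ccc algebras without a strictly positive measure, which goes back to Gaifman [Ga]. We prove what we need in full.

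Section 2 contains the order-theoretic tools. Section 3 deduces Theorem A from the existence of a suitable pair $(S,F)$, which is built in Sections 4 and 5. Section 6 proves Corollary B and Theorem C.

## 2. Positive operators between Stonean spaces

Operators are bounded and linear, and finite powers of Banach spaces carry the maximum norm. If $V$ is clopen in $K$, we identify $C(V)$ with the functions in $C(K)$ that vanish off $V$. Stonean spaces are the Stone spaces of complete Boolean algebras, and we identify elements of the algebra with clopen sets.

We use three standard facts.

- **Modulus.** If $L$ is Stonean and $\Phi:C(K)\to C(L)$ is an operator, there is a positive operator $|\Phi|$ of the same norm with $|\Phi f|\le|\Phi|\,|f|$ for all $f$. For $f\ge0$ it is given by $|\Phi|f=\sup\{\Phi g:|g|\le f\}$.
- **Gluing.** Let $V_n$ be disjoint clopen subsets of a Stonean space $L$, and let $f_n\in C(V_n)$ be uniformly bounded. There is a unique $f\in C(L)$ that equals $f_n$ on each $V_n$ and vanishes off $\overline{\bigcup_nV_n}$.
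- **Sikorski's theorem.** A homomorphism from a subalgebra of a Boolean algebra into a complete Boolean algebra extends to the whole algebra.

For Stonean $K$ and $L$, write $K\preceq L$ if there is a positive operator $J:C(K)\to C(L)$ with $J1_V\neq0$ for every nonempty clopen $V\subseteq K$. Equivalently, $Jf\ne0$ for every nonzero $f\ge0$. Hence $\preceq$ is transitive.

**Lemma 2.1.** Let $K$ and $L$ be Stonean. Each of the following implies $K\preceq L$.

(a) $K$ is a clopen subset or a continuous image of $L$.

(b) $K$ has countably many clopen subsets $V_k\preceq L$ whose union is dense.

(c) $C(K)\hookrightarrow C(L)^m$ for some $m$.

*Proof.* For (a), use extension by zero or composition with the surjection. For (b), take witnesses $J_k$ of norm at most 1 and put $Jf=\sum_k2^{-k}J_k(f|_{V_k})$. For (c), add the moduli of the $m$ components of the embedding. ∎

The next lemma is essentially due to Rosenthal [Ro2].

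**Lemma 2.2.** If $K\preceq L$ and $L$ is ccc, then $K$ is ccc.

*Proof.* Let $J$ witness $K\preceq L$, and suppose $(V_\alpha)$ is an uncountable disjoint family of nonempty clopen subsets of $K$. After passing to an uncountable subfamily, there is $\varepsilon>0$ such that all the open sets $O_\alpha=\{J1_{V_\alpha}>\varepsilon\}$ are nonempty. Each point of $L$ belongs to $O_\alpha$ for at most $\|J\|/\varepsilon$ indices $\alpha$.

Given a nonempty open $O\subseteq L$, choose a point of $O$ for which this number of indices is largest. Intersecting $O$ with the corresponding sets $O_\alpha$ gives a nonempty open set that meets no other $O_\alpha$.

Consequently, a maximal disjoint family of nonempty open sets that each meet only finitely many $O_\alpha$ has dense union. This family is countable, and every $O_\alpha$ meets one of its members. So there are only countably many indices $\alpha$, a contradiction. ∎

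Let $G$ be Stonean. Call a Stonean space $K$ **$G$-small** if $K\preceq G$, and **$G$-large** if no nonempty clopen subset of $K$ is $G$-small.

**Lemma 2.3.** Let $K$ be $G$-large, let $L$ be $G$-small, and let $\Phi:C(K)\to C(L)^m$ be an operator. Every nonempty clopen $V_0\subseteq K$ contains a nonempty clopen $V$ such that $\Phi$ vanishes on $C(V)$.

*Proof.* Let $J$ be the sum of the moduli of the components of $\Phi$. We have $V_0\not\preceq L$, since otherwise $V_0\preceq G$. So $J1_V=0$ for some nonempty clopen $V\subseteq V_0$. For $f\in C(V)$, each component of $\Phi f$ is bounded in absolute value by $\|f\|\,J1_V=0$. ∎

## 3. Proof of Theorem A

The following proposition is proved in Sections 4 and 5.

**Proposition 3.1.** There are a ccc Stonean space $S$ of weight $\mathfrak c^+$, a nonempty closed Stonean subspace $F$, and a continuous retraction $r:S\to F$ with the following properties.

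- **(R0)** There are disjoint nonempty clopen sets $U_n\subseteq S\setminus F$, for $n<\omega$, whose union is dense in $S$.
- **(R1)** For each clopen $V\subseteq S$ there is a Stonean $G$ such that $V$ is $G$-large and $S\setminus V$ is $G$-small.
- **(R2)** For each clopen $W\subseteq S$ disjoint from $F$ there is a Stonean $G$ such that $F$ is $G$-large and $W$ is $G$-small.

Fix these data and put $X=\{f\in C(S):f|_F=0\}$. By (R0), $F$ is nowhere dense. The operator
$$Pf=f-f\circ r$$
is a projection of $C(S)$ onto $X$ of norm at most 2. Since $C(S)$ is 1-injective, $X$ is 2-injective.

Say that $C(K)$ is a **lax retract** of a Banach space $Y$ if there are operators $J:C(K)\to Y$ and $Q:Y\to C(K)$ such that $QJf\ge f$ for all $f\ge0$. No order on $Y$ is involved. The property passes from $Y$ to every space that contains a complemented isomorphic copy of $Y$.

**Lemma 3.2.** $C(F)$ is not a lax retract of $X^m$ for any $m$.

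*Proof.* Suppose $J$ and $Q$ witness that it is, and choose $\varepsilon>0$ with $\varepsilon\|J\|<1$. Regard the elements of $X^m$ as $\mathbb R^m$-valued functions on $S$.

The functions supported in clopen sets disjoint from $F$ are dense in the unit ball of $X^m$. We can therefore choose a clopen $W\subseteq S\setminus F$, an element $g_0$ of the unit ball supported in $W$, and a nonempty clopen subset $V_0$ of $F$ such that
$$Qg_0>\|Q\|-\varepsilon\quad\text{on }V_0.$$
If $g\in X^m$ vanishes on $W$ and $\|g\|\le1$, then $\|g_0\pm g\|\le1$, so $Qg_0\pm Qg\le\|Q\|$. It follows that
$$|Qg|\le\varepsilon\|g\|\ \text{ on }V_0\qquad\text{whenever } g\in X^m \text{ and } g|_W=0. \tag{1}$$

By (R2), Lemma 2.3 applies to the operator $C(F)\to C(W)^m$ given by $f\mapsto(Jf)|_W$. It yields a nonempty clopen $V\subseteq V_0$ such that $J1_V$ vanishes on $W$. By (1), at every point of $V$ we have
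$$1\le QJ1_V\le\varepsilon\|J\|<1,$$
a contradiction. ∎

**Lemma 3.3.** If $T$ is Stonean and $X\hookrightarrow C(T)\hookrightarrow C(S)^m$, then $C(S)$ is a lax retract of $C(T)$.

*Proof.* Let $\Phi:X\to C(T)$ and $\Theta:C(T)\to C(S)^m$ be embeddings. Since $X$ is injective, there is an operator $\Psi:C(T)\to X$ with $\Psi\Phi=\mathrm{id}$. By Lemmas 2.1(c) and 2.2, $T$ is ccc.

*Step 1: find disjoint pieces of $T$ corresponding to the $U_n$.* By (R1), choose $H_n$ such that $U_n$ is $H_n$-large and $S\setminus U_n$ is $H_n$-small. Take a maximal disjoint family of nonempty $H_n$-small clopen subsets of $T$. It is countable, so the closure of its union is an $H_n$-small clopen set by Lemma 2.1(b). Let $T_n$ be the complement of this closure. By maximality, $T_n$ is $H_n$-large.

Suppose $T_n\cap T_k\neq\emptyset$ with $n\ne k$. Apply Lemma 2.3 to the operator $g\mapsto(\Theta g)|_{S\setminus U_n}$ on $C(T_n)$. We obtain a nonempty clopen $V\subseteq T_n\cap T_k$ with $\Theta(C(V))\subseteq C(U_n)^m$. By Lemma 2.1,
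$$V\preceq U_n\preceq S\setminus U_k\preceq H_k.$$
This is impossible because $T_k$ is $H_k$-large. So the sets $T_n$ are pairwise disjoint.

*Step 2: find a lax retraction on each piece.* Note that $C(U_n)\subseteq X$. Define
$$\Phi_n:C(U_n)\to C(T_n),\quad \Phi_nf=(\Phi f)|_{T_n},$$
$$\Psi_n:C(T_n)\to C(U_n),\quad \Psi_ng=(\Psi g)|_{U_n}.$$
The space $U_n$ is $H_n$-large and $T\setminus T_n$ is $H_n$-small. By Lemma 2.3, the clopen sets $V\subseteq U_n$ with $\Phi(C(V))\subseteq C(T_n)$ have dense union in $U_n$. For such a $V$ and for $0\le f\in C(U_n)$,
$$1_Vf=\Psi_n\Phi_n(1_Vf)\le|\Psi_n|\,|\Phi_n|(1_Vf)\le|\Psi_n|\,|\Phi_n|f.$$
By density, $f\le|\Psi_n|\,|\Phi_n|f$ on all of $U_n$.

*Step 3: glue.* The operators $|\Phi_n|$ and $|\Psi_n|$ have norms at most $\|\Phi\|$ and $\|\Psi\|$, respectively. Since $T$ and $S$ are Stonean, gluing gives operators $J:C(S)\to C(T)$ and $Q:C(T)\to C(S)$ with
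$$(Jf)|_{T_n}=|\Phi_n|(f|_{U_n}),\qquad (Qg)|_{U_n}=|\Psi_n|(g|_{T_n}).$$
If $f\ge0$, then $QJf\ge f$ on every $U_n$, and hence on $S$. ∎

*Proof of Theorem A.* Suppose $X\hookrightarrow C(T)\hookrightarrow X^m$ with $T$ Stonean. By Lemma 3.3 there are operators $J,Q$ making $C(S)$ a lax retract of $C(T)$. The operators
$$f\mapsto J(f\circ r),\qquad g\mapsto(Qg)|_F$$
then make $C(F)$ a lax retract of $C(T)$. Since $C(T)$ is injective, its copy in $X^m$ is complemented. Thus $C(F)$ is a lax retract of $X^m$, contrary to Lemma 3.2. ∎

## 4. A family of independent invariants

Put $\kappa=\mathfrak c^+$, so that $\kappa^{\aleph_0}=\kappa$. Choose pairwise disjoint stationary sets
$$E_i\subseteq\{\delta<\kappa:\operatorname{cf}\delta=\omega\}\qquad(i<\kappa).$$
Let $\Omega_i$ be the set of strictly increasing sequences $\eta:\omega\to E_i$ whose supremum also lies in $E_i$. Since $E_i$ contains $\kappa$ many of its limit points, $|\Omega_i|=\kappa$. Put $\Omega=\bigcup_i\Omega_i$.

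Partition $\omega$ into consecutive intervals $I_1,I_2,\dots$ with $|I_n|=n^2$. Call a set $y\subseteq\Omega$ **thin** if, for all $\alpha<\kappa$ and $n\ge1$,
$$\bigl|\{k\in I_n:\ \eta(k)=\alpha\text{ for some }\eta\in y\}\bigr|\le n. \tag{2}$$
A set is thin exactly when all its finite subsets are thin. So the thin sets form a compact subspace $\mathcal K$ of $2^\Omega$. Because the $E_i$ are disjoint,
$$\mathcal K=\prod_{i<\kappa}\mathcal K_i,$$
where $\mathcal K_i$ is the space of thin subsets of $\Omega_i$.

A **condition** is a pair $p=(u,v)$ of finite subsets of $\Omega$. Its **support**, $\operatorname{supp}p$, is the union of the ranges of the sequences in $u\cup v$. This is a countable subset of $\kappa$. The clopen sets
$$[p]=[u,v]=\{y\in\mathcal K:u\subseteq y,\ v\cap y=\emptyset\}$$
form a base of $\mathcal K$. We allow $[p]$ to be empty, and we write $[\eta]$ for $[\{\eta\},\emptyset]$. We have
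$$[u,v]\cap[u',v']=[u\cup u',v\cup v'],$$
$$[u,v]\ne\emptyset\iff u\text{ is thin and }u\cap v=\emptyset. \tag{3}$$

Two consequences will be used.

- **(P1)** If $[p]\neq\emptyset$ and the range of $\eta\in\Omega$ is disjoint from $\operatorname{supp}p$, then $[p]\cap[\eta]\ne\emptyset$.
- **(P2)** Suppose an injection $\operatorname{supp}p\cup\operatorname{supp}q\to\kappa$, applied to the entries of all sequences, carries conditions $p,q$ to conditions $p',q'$. Then $[p]\cap[q]=\emptyset$ if and only if $[p']\cap[q']=\emptyset$.

Indeed, (P1) holds because $\eta$ is injective and uses only new ordinals. Statement (P2) holds because the criterion in (3) is invariant under injective relabelling of ordinals.

**Lemma 4.1.** $\mathcal K$ is ccc.

*Proof.* Consider uncountably many nonempty sets $[u_\xi,v_\xi]$. We may assume that $|u_\xi|\le N$ for a fixed $N\geq 1$. Put $I=I_1\cup\dots\cup I_{2N}$.

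Let $s_\xi$ be the function on $u_\xi\cup v_\xi$ that equals 1 on $u_\xi$ and 0 on $v_\xi$. On the finite set $\{\eta(k):\eta\in u_\xi,\ k\in I\}$, define
$$t_\xi(\alpha)=\{k\in I:\eta(k)=\alpha\text{ for some }\eta\in u_\xi\}.$$
These functions have finite domains and take values in fixed finite sets. By the $\Delta$-system lemma, there are $\xi\ne\zeta$ such that $s_\xi,s_\zeta$ agree on their common domain, and so do $t_\xi,t_\zeta$.

The first agreement shows that $u_\xi\cup u_\zeta$ is disjoint from $v_\xi\cup v_\zeta$. The second shows that $u_\xi\cup u_\zeta$ satisfies (2) for $n\le2N$. For $n>2N$, (2) holds because this union consists of at most $2N$ injective sequences. By (3), the two basic sets meet. ∎

Let $D$ be the complete Boolean algebra of regular open subsets of $\mathcal K$. It is ccc, so each element is a join of countably many sets $[p]$. Hence $|D|=\kappa$. A *complete subalgebra* of $D$ will mean a subalgebra closed under all joins computed in $D$.

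For $\Gamma\subseteq\kappa$, let $D(\Gamma)$ be the complete subalgebra consisting of the preimages of regular open subsets of $\prod_{i\in\Gamma}\mathcal K_i$. If $\Gamma$ and $\Gamma'$ are disjoint, any nonzero element of $D(\Gamma)$ meets any nonzero element of $D(\Gamma')$. Put
$$D_i=D(\{i\}),\qquad D^i=D(\kappa\setminus\{i\}),$$
and let $G_i$ be the Stone space of $D^i$.

**Lemma 4.2.** Let $i,\gamma<\kappa$, and let $\mu:D_i\to C(G_i)$ be finitely additive with nonnegative values. There is $\eta\in\Omega_i$ with $\eta(0)>\gamma$ and $\mu([\eta])=0$.

*Proof.* In this proof, all conditions $p,q$ use only sequences from $\Omega\setminus\Omega_i$. Thus $[p]\in D^i$, and we regard $[p]$ as a clopen subset of $G_i$. Every nonempty open subset of $G_i$ contains a nonempty set of this form.

*Step 1: a counting inequality.* For $\alpha\in E_i$ and $k<\omega$, put
$$w(\alpha,k)=\bigvee\{[\eta]:\eta\in\Omega_i,\ \eta(k)=\alpha\}\in D_i.$$
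Fix $\alpha$ and $n$. By (2) and distributivity, the meet of the elements $w(\alpha,k)$ over any $n+1$ distinct indices $k\in I_n$ is zero. Summing over the atoms of the finite algebra they generate gives
$$\sum_{k\in I_n}\mu(w(\alpha,k))\le n\,\mu(1). \tag{4}$$

*Step 2: make the data uniform in $\alpha$.* For $m\ge1$ put
$$O(\alpha,k,m)=\{x\in G_i:\mu(w(\alpha,k))(x)<1/m\}.$$
Since $G_i$ is ccc, there are conditions $q(\alpha,k,m,l)$, for $l<\omega$, such that $\bigcup_l[q(\alpha,k,m,l)]$ is a dense subset of this open set. Let $N_\alpha$ be the union of their supports over all $k,m,l$. It is countable.

The cardinal $\kappa$ is regular and $\mathfrak c^{\aleph_0}<\kappa$, so the $\Delta$-system lemma for countable sets applies [Ku, Theorem II.1.6]. It gives $Z\subseteq E_i$ of size $\kappa$ and a set $N$ with $N_\alpha\cap N_\beta=N$ for all distinct $\alpha,\beta\in Z$.

For each $\alpha\in Z$, choose an injection $c_\alpha:N_\alpha\to N\sqcup\omega$ that is the identity on $N$. Apply $c_\alpha$ to all entries of all sequences in the array $(q(\alpha,k,m,l))_{k,m,l}$. The result is a countable array of pairs of finite sets of sequences in the fixed countable set $N\sqcup\omega$.

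There are only $\mathfrak c$ such arrays. Shrink $Z$, keeping its size $\kappa$, so that the array is the same for all $\alpha\in Z$. The maps $c_\alpha$ then have the same range. For $\alpha,\beta\in Z$, the bijection
$$c_\alpha^{-1}c_\beta:N_\beta\to N_\alpha$$
fixes $N$ pointwise and carries $q(\beta,k,m,l)$ to $q(\alpha,k,m,l)$ for all $k,m,l$.

*Step 3: choose $\eta$.* The sets $N_\alpha\setminus N$, for $\alpha\in Z$, are pairwise disjoint. So for each $\xi<\kappa$ we can choose $\alpha_\xi\in Z$ and $g(\xi)<\kappa$ such that
$$\{\alpha_\xi\}\cup(N_{\alpha_\xi}\setminus N)\subseteq(\xi,g(\xi)).$$
The ordinals closed under $g$ form a closed unbounded set. By stationarity, there is $\delta\in E_i$ above $\gamma$ that is closed under $g$.

Since $\operatorname{cf}\delta=\omega$, we can choose $\gamma\le\xi_0<\xi_1<\cdots$ cofinal in $\delta$ with $g(\xi_k)\le\xi_{k+1}$. Put $\eta(k)=\alpha_{\xi_k}$. Then $\eta\in\Omega_i$, $\eta(0)>\gamma$, and
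$$N_{\eta(k)}\setminus N\subseteq(\xi_k,\delta)\qquad(k<\omega). \tag{5}$$

*Step 4: show that $\mu([\eta])=0$.* Otherwise, there are $m\geq1$ and a condition $p$ such that $[p]\ne\emptyset$ and $\mu([\eta])\ge1/m$ on $[p]$.

Each of the finitely many sequences in $p$ has its supremum in some $E_j$ with $j\ne i$, so this supremum differs from $\delta$. Hence $\operatorname{supp}p\cap\delta$ is bounded in $\delta$. By (5), we can fix $n>m\|\mu(1)\|$ so large that
$$\operatorname{supp}p\cap(N_{\eta(k)}\setminus N)=\emptyset\qquad\text{for all }k\in I_n. \tag{6}$$
Put $\alpha=\eta(\min I_n)$.

Let $k\in I_n$ and $\beta=\eta(k)$. Since $[\eta]\le w(\beta,k)$, the set $[p]$ is disjoint from $O(\beta,k,m)$. It is therefore disjoint from $[q(\beta,k,m,l)]$ for every $l$.

By (6), the map $c_\alpha^{-1}c_\beta$ extends, by the identity on $\operatorname{supp}p$, to a bijection
$$N_\beta\cup\operatorname{supp}p\to N_\alpha\cup\operatorname{supp}p.$$
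By (P2), $[p]$ is disjoint from $[q(\alpha,k,m,l)]$ for every $l$. As $[p]$ is open, it is disjoint from $O(\alpha,k,m)$.

Thus $\mu(w(\alpha,k))\ge1/m$ on $[p]$ for every $k\in I_n$. Evaluating (4) at a point of $[p]$ gives $n^2/m\le n\|\mu(1)\|$, contrary to the choice of $n$. ∎

**Corollary 4.3.** Let $B'$ be a complete subalgebra of $D$, and let $b\in B'$ satisfy $b\wedge d\in B'$ for all $d\in D_i$. Then $b$, as a clopen subset of the Stone space of $B'$, is $G_i$-large.

*Proof.* Let $0\ne a\le b$ in $B'$, and let $J:C(a)\to C(G_i)$ be positive. For $d\in D_i$ we have $a\wedge d=a\wedge(b\wedge d)\in B'$. So $\mu(d)=J1_{a\wedge d}$ defines a nonnegative finitely additive map on $D_i$.

Choose a condition $p$ with $0\ne[p]\le a$ in $D$, and an ordinal $\gamma<\kappa$ above its support. Lemma 4.2 gives $\eta\in\Omega_i$ with $\eta(0)>\gamma$ and $J1_{a\wedge[\eta]}=0$. By (P1), $a\wedge[\eta]\neq0$. So no $J$ witnesses $a\preceq G_i$. ∎

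## 5. Proof of Proposition 3.1

### The algebras $A$ and $B$

Let $A=D(\{i<\kappa:i\text{ odd}\})$. The algebra $D_0$ is infinite and complete, so it contains pairwise disjoint nonzero elements $z_n$, for $n<\omega$, with join 1.

Every nonzero element of $A$ meets every $z_n$. Hence $A$ embeds in the quotient of $D$ by the ideal generated by the $z_n$. Sikorski's theorem gives a homomorphism
$$h:D\to A,\qquad h|_A=\mathrm{id},\qquad h(z_n)=0\quad(n<\omega).$$

Enumerate $D$ as $(d_i)_{0<i<\kappa}$ so that each element occurs at unboundedly many even indices and at unboundedly many odd indices. Define $B_i$ and $b_i\in B_i$ recursively for $i<\kappa$:

- $B_i$ is the complete subalgebra of $D$ generated by $\{b_j\wedge d:j<i,\ d\in D_j\}$.
- If $i>0$, $d_i\in B_i$, and either $i$ is even or $h(d_i)=1$, put $b_i=d_i$. In all other cases put $b_i=1$.

By induction, $B_i\subseteq D(\{j:j<i\})$. In particular, $b_i\in D^i$.

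Let $B=\bigcup_{i<\kappa}B_i$. Since $D$ is ccc, every join in $D$ is the join of a countable subfamily. Since $\kappa$ has uncountable cofinality, $B$ is therefore a complete subalgebra of $D$. It contains $D_0$ because $b_0=1$, so $|B|=\kappa$.

Let $S$ be the Stone space of $B$. It is Stonean, ccc, and of weight $\kappa$. The enumeration ensures the following.

- **(E1)** Every $b\in B$ equals $b_i$ for some $i$.
- **(E2)** $\{b_i:i\text{ odd}\}=\{b\in B:h(b)=1\}$.

**Lemma 5.1.** For every $i<\kappa$, the clopen set $b_i\subseteq S$ is $G_i$-large, and $S\setminus b_i$ is $G_i$-small.

*Proof.* The first assertion follows from Corollary 4.3. For the second, put
$$H=\{x\in D:x\wedge\neg b_i\in D^i\}.$$
Since $b_i\in D^i$, this is a complete subalgebra of $D$ that contains $D^i$.

We show by induction on $j$ that $b_j\wedge d\in H$ for all $d\in D_j$. The induction hypothesis gives $B_j\subseteq H$, and so $b_j\in H$. If $j\ne i$, then $d\in D^i\subseteq H$, and hence $b_j\wedge d\in H$. If $j=i$, then $b_j\wedge d\wedge\neg b_i=0$, so again $b_j\wedge d\in H$.

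Thus $B\subseteq H$. The relative algebra $\{x\in B:x\le\neg b_i\}$ is therefore a subalgebra of $\{x\in D^i:x\le\neg b_i\}$. By Stone duality, $S\setminus b_i$ is a continuous image of a clopen subset of $G_i$. Now apply Lemma 2.1(a). ∎

### The retraction

Let $A_0$ be the subalgebra generated by the elements $[\eta]$ with $\eta\in\Omega_i$ and $i$ odd. It is dense in $A$. We claim that the assignment
$$e([\eta])=b_i\wedge[\eta]\qquad(\eta\in\Omega_i,\ i\text{ odd})$$
extends to a homomorphism $A_0\to B$. By the usual extension criterion for Boolean algebras, it suffices to check that
$$[u,v]=0\quad\Longrightarrow\quad\bigwedge_{\eta\in u}e([\eta])\wedge\bigwedge_{\eta\in v}\neg e([\eta])=0$$
for finite sets $u,v$ of such sequences. By (3), if $[u,v]=0$ then either $u\cap v\ne\emptyset$ or $u$ is not thin. The first case is immediate. In the second, $\bigwedge_{\eta\in u}e([\eta])\le[u,\emptyset]=0$.

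By Sikorski's theorem, $e$ extends further to a homomorphism $e:A\to B$. By (E2), $he$ is the identity on $A_0$. Each $a\in A$ is the join of the elements of $A_0$ below it, so $he(a)\ge a$. Applying this to $\neg a$ as well gives $he=\mathrm{id}_A$.

By Stone duality, $h|_B$ identifies the Stone space of $A$ with a nonempty closed subset $F\subseteq S$, and $e$ induces a retraction $r:S\to F$. A clopen set $b\in B$ contains $F$ exactly when $h(b)=1$, and is disjoint from $F$ exactly when $h(b)=0$.

### Verification

For (R0), take $U_n=z_n$. Property (R1) follows from (E1) and Lemma 5.1.

For (R2), let $W$ be clopen and disjoint from $F$. By (E2), $W=S\setminus b_i$ for some odd $i$, so $W$ is $G_i$-small by Lemma 5.1. Since $D_i\subseteq A$, Corollary 4.3 with $B'=A$ and $b=1$ shows that $F$ is $G_i$-large.

This proves Proposition 3.1 and completes the proof of Theorem A. ∎

## 6. Consequences

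### Proof of Corollary B

(1) The space $X_{\mathbb C}=\{f\in C(S,\mathbb C):f|_F=0\}$ is 2-injective as a complex Banach space, again by means of the projection $P$. Suppose it were isomorphic to $C(T,\mathbb C)$ with $T$ Stonean. As real spaces we would have $X^2\cong C(T\sqcup T)$, contrary to Theorem A.

(2) Identify $C(S/F)$ with the functions on $S$ that are constant on $F$. For $x_0\in F$, the map $f\mapsto Pf+f(x_0)1$ is a projection of $C(S)$ onto this subspace, of norm at most 3. Moreover,
$$X\hookrightarrow C(S/F)\cong X\oplus\mathbb R\hookrightarrow X^2,$$
so Theorem A applies.

(3) We recall three facts from [Sc, Lecture II]. For Stonean $T$, the condensed abelian group $\mathbb Z[T]$ is compact projective. It satisfies $\operatorname{Hom}(\mathbb Z[T],\mathbb R)=C(T)$, where $\mathbb R$ has its usual topology. Finally, it is the sheafification, with respect to finite clopen partitions, of the functor that sends a Stonean space $T'$ to the free abelian group on $C(T',T)$.

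Thus a morphism $\mathbb Z[T']\to\mathbb Z[T]$ is given, on each piece of a finite clopen partition of $T'$, by a finite integer combination of continuous maps into $T$. The induced linear map $C(T)\to C(T')$ is therefore bounded.

Regard $r$ as a self-map of $S$, and let $M$ be the image of the idempotent $1-\mathbb Z[r]$ on $\mathbb Z[S]$. As a retract of $\mathbb Z[S]$, it is compact projective.

Suppose $M\cong\mathbb Z[T]$ with $T$ Stonean. Then there are morphisms $a:\mathbb Z[T]\to\mathbb Z[S]$ and $b:\mathbb Z[S]\to\mathbb Z[T]$ with $ba=1$ and $ab=1-\mathbb Z[r]$. Applying $\operatorname{Hom}(-,\mathbb R)$ gives bounded operators with $a^*b^*=\mathrm{id}$ and $b^*a^*=P$. Hence $C(T)$ is isomorphic to $P(C(S))=X$, contrary to Theorem A. ∎

### Proof of Theorem C

We first show that every operator is locally close to a scalar.

**Lemma 6.1.** Let $K$ be Stonean, let $R$ be an operator on $C(K)$, and let $\varepsilon>0$. Every nonempty clopen $V_0\subseteq K$ contains a nonempty clopen $V$ such that, for some scalar $c$,
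$$\|1_VRf-cf\|\le\varepsilon\|f\|\qquad\text{for all }f\in C(V).$$

*Proof.* The conclusion passes to smaller clopen sets, and $R=|R|-(|R|-R)$. So we may assume that $R$ is positive.

Let $c$ be the infimum of $\max_VR1_V$ over all nonempty clopen $V\subseteq V_0$. For every such $V$ we have $R1_V\ge c$ on $V$. Otherwise, $R1_{V'}\le R1_V<c$ would hold on some nonempty clopen $V'\subseteq V$, contradicting the definition of $c$.

Now choose $V$ with $\max_VR1_V\le c+\varepsilon$. The operator $f\mapsto1_VRf-cf$ on $C(V)$ is nonnegative on indicator functions, so it is positive. Its norm is the norm of its value at $1_V$, which is at most $\varepsilon$. ∎

Since $C(U_0)\subseteq X\subseteq C(S)$, Theorem C will follow once we show that $C(U_0)^2$ does not embed in $C(S)$.

Suppose it does. Since $C(U_0)^2$ is injective, there are operators $\Phi_j:C(U_0)\to C(S)$ and $\Psi_j:C(S)\to C(U_0)$, for $j=1,2$, with
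$$\Psi_j\Phi_k=\delta_{jk}\,\mathrm{id}.$$
Let $M$ bound their norms, and let $\varepsilon>0$.

Apply Lemma 6.1 successively to the four operators $1_{U_0}\Phi_k$ and $\Psi_j|_{C(U_0)}$. This gives a single nonempty clopen $V\subseteq U_0$ and corresponding scalars $\varphi_k$ and $\psi_j$, each of absolute value at most $M+\varepsilon$.

By (R1) and Lemma 2.3, there is $f\in C(V)$ of norm 1 such that $\Phi_1f$ and $\Phi_2f$ both lie in $C(V)$. Then $\delta_{jk}f=1_V\Psi_j\Phi_kf$, and so
$$|\delta_{jk}-\psi_j\varphi_k|\le\|1_V\Psi_j\Phi_kf-\psi_j\Phi_kf\|+|\psi_j|\,\|\Phi_kf-\varphi_kf\|\le\varepsilon(2M+\varepsilon).$$
As $\varepsilon$ is arbitrary, the $2\times2$ identity matrix is a limit of the singular matrices $(\psi_j\varphi_k)$. This is impossible. ∎
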